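\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\def\IR{{\mathbb R}}
\def\pQ{{\partial Q}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\db{\bar\partial}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Ergodicity of planar defocusing billiards\\ with arbitrary flat walls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hyperbolic billiards with focusing walls are constructed by keeping
these walls far enough from the other curved walls and from the
corners. Such billiards have long been expected to be ergodic. The
existing theorems, even those on complete hyperbolicity, need
additional assumptions on the trajectories that hit only flat walls,
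and these have been verified only for special tables. We prove
ergodicity and the Bernoulli property with no such assumptions. In
particular, rounding off a single corner of any convex polygon produces
a Bernoulli billiard.
\end{abstract}

\section{Introduction}

Our purpose is to prove that planar billiards built by the defocusing
mechanism are ergodic, however their flat walls are arranged.

Two mechanisms make billiards hyperbolic. A dispersing wall spreads a
narrow beam of rays at once \cite{Si}. A focusing wall makes the beam
converge, but after a long enough flight the beam passes through its
focus and spreads again. The second mechanism was discovered by
Bunimovich for circular arcs \cite{Bu79}. Wojtkowski \cite{Wo} and
Markarian \cite{Ma} found large classes of other admissible arcs, and
Donnay \cite{Do} and Bunimovich \cite{Bu92} arrived at the general
notion of an absolutely focusing arc.

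The resulting billiards are conjectured to be ergodic, see
\cite{Bu03,DM13b}. This has been proved for many families of tables
\cite{Bu79,Bu90,Sz,LW}. Chernov and Troubetzkoy \cite{CT} proved it for
convex polygons with a circular pocket at \emph{every} vertex. The most
general results are those of Del Magno and Markarian
\cite{DM13a,DM13b,DM17}. They assume that almost every trajectory hits
a curved wall, and under some further conditions they show that almost
every phase point has a neighborhood in one ergodic component. They
deduce ergodicity for a class of tables that includes Donnay's convex
tables.

The obstacle to a general theorem is the set of trajectories that
\emph{never leave the flat walls}. They belong to a polygonal billiard
and have no hyperbolicity, and they cause three separate difficulties.
First, they might have positive measure. Second, they might fill a
subset of positive length of a singularity curve. This would violate
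the Sinai--Chernov Ansatz, which is a hypothesis of the local ergodic
theorems in \cite{SC,LW,DM13a}. Third, they might separate one ergodic
component from another. As far as we know, even for a general convex
polygon with one rounded corner, neither ergodicity nor hyperbolicity
almost everywhere has been established.

There has been progress on related questions. Chernov and Sim\'anyi
\cite{CS} removed the Ansatz from the local ergodic theorem for planar
billiards without focusing walls. A recent preprint of OpenAI
\cite{OA}, which uses the angular Fourier analysis of Forni and Moll
\cite{FM}, proves that irrational triangles are ergodic. Rodriguez
Hertz, Rodriguez Hertz and Wu \cite{RRW} proved that flat geodesics
have measure zero on closed nonpositively curved surfaces of negative
Euler characteristic. None of these works allows focusing.

Here we remove all three difficulties. We first show that an invariant
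set has locally finite perimeter in the collision space of each curved
wall, and then that its boundary there is empty. De Giorgi's structure
theorem takes the place of the usual coverings by parallelograms. The
Ansatz is avoided by comparison with a parallel singular ray, a device
from \cite{CS}. We then replace the curved walls by polygonal lines and
obtain an invariant function on a flat surface, to which the method of
\cite{OA} applies.

\section{Statement of the result}

A \emph{table} is a compact connected domain $Q\subset\IR^2$ whose
boundary is a finite union of compact $C^3$ arcs, called \emph{walls}.
They meet only at their endpoints, called \emph{vertices}. Two walls
meet at each vertex, with an interior angle in $(0,2\pi)$. Every wall
is flat, dispersing (convex inward) or focusing (convex outward), and
the curvature of a curved wall does not vanish.

A \emph{link} is the directed segment of a billiard trajectory between
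two consecutive collisions. The billiard map $T$ acts on the space
$\cM$ of links. We describe a directed line by its direction $\theta$
and its signed distance $b$ from an origin. Then $T$ preserves the
finite measure $d\nu=d\theta\,db$. A point of a trajectory is
\emph{singular} if it is a vertex or a point of tangency with $\pQ$. A
piece of trajectory without singular points is \emph{regular}.

A \emph{beam} is a nonzero tangent vector $\xi=(d\theta,db)$ carried
along a trajectory, and $\|\xi\|$ is its Euclidean norm. Its width
$J(t)$ is the normal displacement of the trajectory at time $t$, with
the sign chosen so that $J$ is continuous. The function $J$ is linear
between collisions with curved walls. At such a collision put
$$
   d=R\cos\varphi,
$$
where $R$ is the radius of curvature and $\varphi$ is the angle between
the trajectory and the normal. Then $J'$ jumps by $2J/d$ at a
dispersing wall and by $-2J/d$ at a focusing one. A beam is
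\emph{divergent} if $JJ'\ge0$, \emph{convergent} if $JJ'\le0$, and
\emph{parallel} if $J'=0$. It \emph{focuses} where $J=0$.

We assume that each focusing wall $\Gamma$ either turns by at most
$\pi$ or is a proper arc of a circle. The segment joining its endpoints
is its \emph{chord}, and its convex hull is its \emph{pocket}. We
assume that the pocket meets $\pQ$ only along $\Gamma$. A \emph{run} is
a maximal sequence of consecutive nontangential reflections in the
closed arc $\Gamma$, all other walls being ignored. A \emph{passage} is
a finite run that avoids the endpoints of $\Gamma$.

The defocusing mechanism is described by a continuous function $D\ge0$
on the compact set of unit vectors that are based on a focusing wall
and point inward or tangentially. For a run we denote by $D_-$ and
$D_+$ its values on the reversed incoming vector and on the outgoing
vector. On circular walls longer than a semicircle we require $D=d$.

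\medskip\noindent\textbf{Focusing condition (F)}. For every finite run,
each beam that is divergent at distance $D_-$ before the first
collision focuses strictly between any two consecutive collisions. It
focuses again after the last collision, at distance at most $D_+$.

\medskip\noindent\textbf{Separation condition (S)}. There is
$\lambda>0$ with the following property. Let a trajectory leave a
focusing wall through its open chord, and follow it through flat
reflections until it first meets a vertex or a curved wall, if it ever
does. Then it travels at least $D_++\lambda$. If it arrives at an
interior point of a focusing wall, it travels at least
$D_++D_-+\lambda$, where $D_-$ belongs to the new run.
\medskip

\begin{theorem}\label{main}
Let $Q$ be a table with at least one focusing wall, satisfying {\rm(F)}
and {\rm(S)}. Then the billiard flow is ergodic, and the map $T$ has
nonzero Lyapunov exponents almost everywhere and is Bernoulli.
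\end{theorem}

Wojtkowski's arcs \cite{Wo} are those for which every link joining two
points of the arc has length at least $d_0+d_1$, the sum of the values
of $d$ at its ends. They satisfy (F) with $D=d$. Indeed, a beam that is
divergent at distance $d$ before a collision focuses at a distance
between $d/2$ and $d$ after it. Circular arcs are of this kind. For
smooth absolutely focusing arcs, (F) with a constant $D$ is the
property provided by Donnay's cone field \cite{Do}.

\begin{corollary}
Suppose that $Q$ has a focusing wall, and that every focusing wall is a
circular arc whose closed disc lies in $Q$ and is disjoint from the
other curved walls. Then $T$ is Bernoulli. In particular, this holds
for any convex polygon with one corner rounded off by an arc of a disc
that is inscribed in that corner and contained in the polygon.
\end{corollary}

\noindent\emph{Proof}. Take $D=d$, and let $\tau$ be the distance
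travelled in (S). The trajectory first crosses the disc, so
$\tau\ge2d$. If $d$ is small, it starts near an endpoint of the arc and
moves away from the arc almost tangentially. The wall attached there is
flat. Hence $\tau\ge c$ in all cases, for some $c>0$, and
$\tau-d\ge c/2$. Suppose the trajectory arrives at a focusing wall,
with the value $d'$. Then $\tau\ge2d+2d'$ if there is a flat reflection
on the way. Otherwise $\tau\ge2\max(d,d')+c$, after decreasing $c$.
Either way $\tau-d-d'\ge c/2$. \qed\medskip

The positive gap $\lambda$ is used throughout the proof. The theorem
does not cover tables on the borderline $\lambda=0$, nor hyperbolic
tables that violate separation, such as the lemons of \cite{FH}.

\section{Proof of the result}

We write $C$ and $c$ for positive constants that depend only on the
table and, later, on a fixed coordinate disc. Put $D_*=\max D$. Our
first lemma concerns a single focusing wall.

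\begin{lemma}\label{runs}
Let a focusing wall $\Gamma$ turn by at most $\pi$, and let $\eta>0$.
There is $N$ such that every run on $\Gamma$ that contains a collision
with $\cos\varphi\ge\eta$ either oscillates along the chord, or has at
most $N$ collisions, all with $\cos\varphi\ge1/N$.
\end{lemma}

\noindent\emph{Proof}. Complete $\Gamma$ to a closed convex $C^3$ curve
of positive curvature. Inside this curve the length of a link is
comparable to $\cos\varphi$ at either end, so it is enough to bound the
number of collisions. Choose a unit vector $e$ such that the inward
normal $n$ satisfies $\la n,e\ra>0$ in the interior of $\Gamma$. Along
a run the height $h=\la q,e\ra$ of the particle is a convex function of
time, whose slope jumps by $2\cos\varphi\,\la n,e\ra$ at each
collision.

Suppose there is no bound. By compactness and time reversal, the runs
in question accumulate on a run that is infinite in the future. It
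lasts an infinite time by Halpern's theorem \cite{Ha}. Thus
$\sum\cos\varphi_k=\infty$, and the bounded convex function $h$ is
nonincreasing. Since $\sum\cos\varphi_k\la n_k,e\ra\le1$, the
collisions accumulate at an endpoint $a$ with $\la n(a),e\ra=0$, and
$h\ge h(a)$ along the run. But $a$ is a strict local maximum of $h$ on
$\Gamma$. So the run visits $a$, and from then on $h$ is constant and
$\la n_k,e\ra=0$. This means that the run oscillates along the chord.

In that case $u=h(a)-h$ is nonnegative in the pocket, and
$\la n,e\ra\ge cu$ on $\Gamma$. Let another run follow the oscillation
closely for a long time $L$, and let $m>0$ be the maximum of $u$ during
this time. By concavity, $u\ge m/4$ and $|u'|\le4m/L$ on the middle
half of the time interval. The collisions in this half decrease $u'$ by
at least $cLm$. Hence $L$ is bounded, a contradiction. \qed\medskip

On a circular wall a run is a piece of an orbit of a rotation, and it
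is infinite only if it is periodic. Thus for every focusing wall a ray
entering through the open chord starts a finite run, almost every
collision belongs to a passage, and only countably many infinite runs
contain an endpoint.

When a trajectory enters or leaves a pocket through the open chord, we
call its piece of length $D_-$ before the run, or $D_+$ after the run,
a \emph{zone}. Times outside runs and open zones are \emph{free}. A
link is \emph{outer} unless both its ends lie on the same focusing
wall. The transition from one outer link to the next is a \emph{step}.
A step is \emph{flat} if it is a flat reflection, and \emph{curved} if
it is a dispersing reflection or a whole passage.

Since $Q$ has no cusps, there is $N_0$ such that any $N_0$ consecutive
flat or dispersing reflections take time at least $c$, see
\cite[Chapter~2]{CM}. Fix $N_1$ such that any $N_1$ consecutive flat
reflections take time at least $D_*+\operatorname{diam}Q+2$. A beam
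along a regular future trajectory is \emph{stable} if it is convergent
at all free times.

\begin{lemma}\label{optics}
Along a regular trajectory, a beam that is divergent at a free time is
divergent at all later free times. At these times $JJ'$ does not
decrease, and the beam is not parallel unless it was so initially.
Moreover, there is $\Lambda>1$ such that the values $\xi_k$ of a stable
beam on successive outer links $x_k$ satisfy, for $i\le j$:
\begin{itemize}
\item[\rm(a)] $\|\xi_j\|\le C\Lambda^{-r}\|\xi_i\|$, where $r$ is the
number of curved steps between $x_i$ and $x_j$;
\item[\rm(b)] $\|\xi_j\|\le C\|\xi_i\|/(j-i+1)$, if all steps between
$x_i$ and $x_j$ are flat and one of the next $N_1$ steps is curved.
\end{itemize}
\end{lemma}

\noindent\emph{Proof}. We follow the vector $(J,J')$. A flight of
length $t$ acts by $\mat1t01$, and a dispersing reflection by
$\mat10k1$ with $k\ge c$. A passage together with its two zones acts by
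a matrix $\mat{a_1}{a_2}{a_3}{a_4}$ of determinant one. By (F) its
entries are nonnegative, up to an overall sign that we ignore. A
parallel beam focuses in the outgoing zone, so $a_1\le D_*a_3$. Time
reversal interchanges $a_1$ and $a_4$, so also $a_4\le D_*a_3$. As
$a_1a_4\ge1$, we obtain
$$
   a_3\ge 1/D_* .
$$
By (S) we can add to each zone a margin of length $\lambda/2$, without
overlaps and without meeting a curved wall. The matrix of a passage
then has all its entries $\ge c$. Call such a matrix \emph{strong}. Any
$2N_0+1$ consecutive curved steps contain a strong factor. This is
either a passage, or a product containing a dispersing reflection with
flights of total length $\ge c$ on both sides.

A nonnegative matrix of determinant one changes $JJ'$ into
$$
   a_1a_3J^2+(1+2a_2a_3)JJ'+a_2a_4J'^2 ,
$$
and it has $a_4>0$. This gives the first assertions. For a divergent
beam, a strong factor multiplies $JJ'$ by at least $1+c$ and also makes
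it at least $c(J^2+J'^2)$. Before the first passage neither $|J|$ nor
$|J'|$ decreases. Hence, between free times outside the margins, the
vector $(J,J')$ of a divergent beam grows by a factor at least
$c\Lambda^r$ in $r$ curved steps. Each outer link is joined to such a
time by a piece of trajectory of bounded length with only flat
reflections, so $\|\xi\|$ is comparable to $|J|+|J'|$ at that time.
Reversing time gives (a).

A stable beam arriving at a curved step focuses within a bounded
distance of the collision. The focus lies in the zone for a passage, by
(F) reversed, and at most $1/k$ beyond the wall for a dispersing
reflection. So in (b) we have $\|\xi_j\|\le C|J'|$ and
$\|\xi_i\|\ge c(j-i+1)|J'|$. \qed\medskip

Almost every trajectory that meets a curved wall makes curved steps
with positive frequency, so its Lyapunov exponents are nonzero. By the
theory of Katok and Strelcyn \cite{KS}, almost every such point has
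$C^1$ local stable and unstable manifolds. They contract exponentially
under forward and backward iterates respectively, and both families are
absolutely continuous.

By a \emph{stable curve} through $x$ we mean an arc containing $x$ that
some $T^k$, $k\ge0$, maps smoothly into the local stable manifold of
$T^kx$. Its points have regular futures, which hit the same sequence of
walls. Its tangent vectors are stable beams, because by
Lemma~\ref{optics} a beam with $JJ'>0$ at a free time cannot contract
to zero. Unstable curves are defined by time reversal. Hopf's argument
and absolute continuity give the following standard fact, cf.\
\cite{KS,LW}.

\medskip\noindent\textbf{(H)} Let $f$ be the indicator of a set that is
invariant under a power of $T$. For almost every pair $(x,y)$, if a
stable curve through $x$ crosses an unstable curve through $y$
transversally, then $f(x)=f(y)$.
\medskip

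For a curved wall $\Gamma$ let $E_\Gamma$ be the set of outer links
arriving transversally at interior points of $\Gamma$, parametrized by
the point and the direction of arrival. It is a connected surface. For
a focusing wall it is the set of lines crossing the open chord inward.

Fix a point of $E_\Gamma$ and choose the origin on its line. If
$\Gamma$ is focusing, put the origin at distance $D_-+\lambda/2$ before
the collision. If $\Gamma$ is dispersing, put it at distance $\tau_0/2$
before the collision, where $\tau_0<\lambda$ is so small that nearby
links do not meet $\pQ$ within distance $\tau_0$ before arrival. In
these coordinates $J=db+t\,d\theta$, where $t$ is measured along the
line from the foot of the origin. On nearby lines, stable beams focus
at $t\in[c,1/c]$, as we saw in the last proof. By (S) and the
continuity of $D$, unstable beams are parallel or focus at $t\le-c$.

We have thus found two closed cones, meeting only at zero, that contain
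the tangents of all stable and all unstable curves near our point. Let
$U$ be a coordinate disc about this point whose double lies in this
neighborhood. There is $\kappa\in(0,1/2)$ such that, for small
$\delta$,
\begin{equation}\label{cross}
\parbox{0.85\textwidth}{a stable and an unstable curve cross if they
extend by $\delta$ on both sides of two points of $U$ that are at most
$\kappa\delta$ apart.}
\end{equation}

If the future of $x$ is singular, its \emph{index} is the number of
steps completed before the first singular point. The past index is
defined likewise.

\begin{lemma}\label{sing}
For all $p\in U$ outside a countable set, the past or the future of $p$
is regular. If the future of such a $p$ is singular, there is a $C^1$
curve $\gamma$ through $p$, whose tangent at $p$ is outside the
unstable cone, with the following property: for each $n$, all points
sufficiently near $p$ that have index less than $n$ lie on $\gamma$.
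The same holds for the past and the stable cone.
\end{lemma}

\noindent\emph{Proof}. The lines through a vertex form a smooth curve,
and so do the tangent lines of a dispersing wall. The tangent vector of
this curve is the beam that focuses at the singular point. We call it
the \emph{fan}.

A fan is divergent and not parallel at all later free times, up to the
next singular point. This follows from (S) and Lemma~\ref{optics},
unless the trajectory starts from an endpoint of a focusing wall into
its pocket. In that case apply (F) to the reversed run. It shows that a
beam convergent at the end of the outgoing zone has $J\ne0$ at every
collision of the run. So the fan has $JJ'>0$ at the end of the zone,
and we continue as before. Symmetrically, a fan is convergent and not
parallel at earlier free times.

Call a piece of trajectory between two consecutive singular points a
\emph{connection}. We claim that there are only countably many. It is
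enough to show that the fans of the two ends are not proportional, for
then the connection is isolated among those with the same sequence of
walls and the same kind of ends. If the connection has an interval of
free times, we have just shown this. Otherwise, by (S), it lies in one
pocket and is part of a run, which we may assume finite. By (F) there
is a beam whose widths $J_k$ at the collisions of this run alternate in
sign. Let $K_k$ be the widths of the first fan, let $\omega\ne0$ be the
Wronskian of the two beams, and let $\tau_k$ be the lengths of the
links. Then
$$
   \frac{K_{k+1}}{J_{k+1}}-\frac{K_k}{J_k}
   =\frac{\tau_k\,\omega}{J_kJ_{k+1}}
$$
has a constant sign, so $K_k$ vanishes only once. The claim follows.

At a vertex $z$, let $G_z$ be the group generated by the reflections in
the two tangent lines. Call a direction at $z$ exceptional if its
$G_z$-orbit contains a tangent direction, or the initial direction of a
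connection or of an infinite run. Discard all $p$ whose trajectory, in
either direction, first becomes singular at a vertex with an
exceptional direction, or at a tangency that begins a connection.
Discard also all $p$ lying on connections. Only countably many points
are discarded.

Let $p$ be a remaining point with a singular future, and let $z$ be its
first singular point. The past of $p$ is regular. Let $\gamma$ consist
of the nearby points whose corresponding link hits the vertex $z$, or
is tangent to the wall near $z$. Its tangent at $p$ is the fan, which
focuses at a finite $t>0$ and so is outside the unstable cone. A nearby
trajectory off $\gamma$ makes a bounded number of regular collisions
near $z$. It then follows either the straight continuation of the
tangent line, or a trajectory from the vertex whose direction is in the
$G_z$-orbit of the incoming one. These trajectories are regular and
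have no infinite runs. Hence the index tends to infinity as we approach
$p$ off $\gamma$. The past is treated in the same way. \qed\medskip

For almost every $x\in U$ and every small $\delta$,
\begin{equation}\label{grow}
\parbox{0.85\textwidth}{there is a stable curve through $x$, each half
of which has length at least $\delta$ or ends at a point with a
singular future.}
\end{equation}
Indeed, by recurrence there are $\rho>0$ and arbitrarily large $k$ for
which $T^kx\in U$ and the local stable manifold of $T^kx$ extends by
$\rho$ on both sides. Take the maximal arc through $x$ that $T^k$ maps
smoothly into this manifold. If $k$ is large, then by
Lemma~\ref{optics}(a) a half shorter than $\delta$ has an image shorter
than $\rho$. Its end must then be singular, or the arc could be
extended.

Let $B^s_n(\delta)$ be the set of $x\in U$ joined, by a stable curve of
length less than $\delta$, to a point $x_*$ with a singular future of
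index at least $n$. Here $x_*$ is an end of the curve and does not
belong to it. Define $B^u_n(\delta)$ by time reversal, and put
$B_n(\delta)=B^s_n(\delta)\cup B^u_n(\delta)$.

\begin{lemma}\label{tail}
There are finite constants $\beta_n\to0$, $n\ge0$, such that
$\nu(B_n(\delta))\le\beta_n\delta$ for all small $\delta$.
\end{lemma}

\noindent\emph{Proof}. We estimate $B^s_n(\delta)$. We use only that
the links in $U$ all end, or all begin, at a regular collision with a
curved wall, so the proof also applies after time reversal.

Let $W$ be a stable curve of length less than $\delta$ from $x$ to
$x_*$. Let $j$ be the index of $x_*$ and $z$ its first singular point.
Denote by $x_j$ the $j$th outer link of $x$, by $r$ the number of
curved steps before it, and by $\eps$ the length of the curve formed by
the lines of the $j$th outer links of $W$. By Lemma~\ref{optics}(a),
\begin{equation}\label{eps}
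   \eps\le C\Lambda^{-r}\delta .
\end{equation}

Let $Z_0$ be the set of lines that pass through a vertex or are tangent
to a dispersing wall. We enlarge it to a set $Z$ as follows. For each
focusing wall turning by at most $\pi$, add the incoming lines of the
finite runs that hit an endpoint with $\cos\varphi\ge\sin\alpha$, where
$\alpha<\pi$ is the angle of the pocket at that endpoint. By
Lemma~\ref{runs}, $Z$ is covered by finitely many compact $C^1$ curves.
Almost every line carries a bounded number of links. Therefore the
links whose lines are within $\eps$ of $Z$ have measure $O(\eps)$.

We claim that the line of $x_j$, or of a link in or just after the
passage begun by $x_j$, is within $C\eps$ of $Z$. This is clear if $z$
lies on the $j$th outer link of $x_*$. Otherwise that link begins a run
on a focusing wall $\Gamma'$, and $z$ is an endpoint of $\Gamma'$.
There are three cases.
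\begin{itemize}
\item $\Gamma'$ is a circular arc longer than a semicircle. Between the
midpoints of successive chords of the circle, $(J,J')$ is multiplied by
$-\mat10{2/d}1$. A stable beam is convergent at the last midpoint,
because $D=d$. So its norm on every link of the passage is at most $C$
times its norm on the incoming link. We take the link whose limit
passes through $z$.
\item $\Gamma'$ turns by at most $\pi$, and the trajectories of $W$
near $x_*$ leave the pocket on passing $z$, with or without a
reflection there. The lines of their outgoing links converge to a line
through $z$. We take $x_{j+1}$ and use Lemma~\ref{optics}(a).
\item $\Gamma'$ turns by at most $\pi$, and these trajectories reflect
near $z$ and then hit $\Gamma'$ again. In the limit both links at $z$
lie in the pocket, which forces $\cos\varphi\ge\sin\alpha$ there. So
the line of the $j$th outer link of $x_*$ is in $Z$, and we take $x_j$.
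\end{itemize}
The link $x$ is recovered from the chosen link by going back through
$r$ or $r+1$ curved steps. Since $T$ preserves $\nu$, we conclude that
\begin{equation}\label{count}
\parbox{0.85\textwidth}{for given $r$ and $\eps_0$, the points $x$ with
$\eps\le\eps_0$ have measure at most $C\eps_0$.}
\end{equation}
Summing over $r$ with \eqref{eps} gives $\nu(B_0^s(\delta))\le C\delta$.

Now fix integers $r_0$ and $\ell\ge N_1$, and let
$j\ge(r_0+1)(\ell+1)$. The points with $r>r_0$ have measure at most
$C\Lambda^{-r_0}\delta$. If $r\le r_0$, the first $j$ steps include
$\ell$ consecutive flat ones. Unless
\begin{equation}\label{long}
\parbox{0.85\textwidth}{the $\ell$ steps before $x_j$ and the $N_1$
steps after $x_j$ are all flat,}
\end{equation}
parts (a) and (b) of Lemma~\ref{optics} give $\eps\le C\delta/\ell$. By
\eqref{count} these points have measure at most $C(r_0+1)\delta/\ell$.

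It remains to treat the case \eqref{long}, in which no additional
contraction is available. Here we compare $x_j$ with a parallel
singular ray, as in \cite{CS}. Parametrize $W$ and its end by
$s\in[0,1]$, from $x$ to $x_*$. Let $L_s$ be the line of the $j$th
outer link, so that $z\in L_1$. These links start on a flat wall $e$,
after $m\ge\ell$ flat reflections that follow a collision with a curved
wall $\Gamma'$. Unfold these reflections. The trajectories from
$\Gamma'$ to $e$ become segments $\sigma_s\subset L_s$, which are
regular for all $s\in[0,1]$.

Take Cartesian coordinates $(t,y)$ with $L_0$ as the $t$-axis. Write
$z=(t_z,y_z)$, and let $L_s$ be the graph of $g_s(t)$. By the choice of
$N_1$, the beams tangent to $W$ are still convergent at a free time
beyond $t_z+1$, with no curved step in between. So, for a suitable
direction of the $y$-axis,
$$
   \partial_s g_s(t)>0\quad\text{for } t\le t_z+1,
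   \qquad \partial_s\partial_t g_s\le0 .
$$
In particular $g_1$ is nonincreasing and $0\le y_z\le C\eps$. Every
point with $t\le t_z$ and $0\le y\le y_z$ lies on exactly one of the
lines $L_s$, and $s$ depends continuously on the point.

Consider a horizontal line at a height $y\in[0,y_z]$. It crosses $e$ at
the end of one of the segments $\sigma_s$, because the heights of these
ends range from $0$ to at least $y_z$. Traced backward from there, it
stays between $L_0$ and $L_1$, hence in the union of the segments
$\sigma_s$, until it reaches the beginning of one of them. Thus its
backward trajectory makes the same $m$ flat reflections and then hits
$\Gamma'$.

One of these horizontal lines belongs to $Z_0$. If $z$ is a vertex,
take $y=y_z$. Suppose $z$ is a tangency. The links with $s<1$ end on a
flat wall, so near $z$ the dispersing wall lies above $L_1$. It is the
graph of a strictly convex function whose slope at $z$ is in
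$[-C\eps,0]$. Moving forward along it by $O(\eps)$, we reach a vertex
or a horizontal tangent. The height of that point is at most $y_z$, and
it is nonnegative because $g_1\ge0$ there.

Let $\Theta_\ell$ be the set of directions of those lines in $Z_0$ that
cross a flat wall at a point whose backward trajectory makes at least
$\ell$ flat reflections \emph{and then hits a curved wall}. Each
direction has a bounded number of lines in $Z_0$. So the sets
$\Theta_\ell$ decrease to the empty set, and their measures
$|\Theta_\ell|$ tend to zero. We have shown that in the case
\eqref{long} the link $x_j$ has its direction in $\Theta_\ell$ and lies
within $C\delta$ of a parallel line of $Z_0$. Such links have measure
at most $C\delta|\Theta_\ell|$. Counting as in \eqref{count}, we obtain
$$
   \nu(B^s_n(\delta))\le
   C\delta\Bigl(\Lambda^{-r_0}+(r_0+1)\bigl(\ell^{-1}+|\Theta_\ell|\bigr)\Bigr)
$$
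for $n\ge(r_0+1)(\ell+1)$. Choose first $r_0$ and then $\ell$ large.
\qed

\begin{lemma}\label{local}
Let $f$ be the indicator of a set that is invariant under a power of
$T$. Then $f$ is constant almost everywhere on each $E_\Gamma$.
\end{lemma}

\noindent\emph{Proof}. Since $E_\Gamma$ is connected, it is enough to
consider a disc $U$ as above. By (H), \eqref{cross} and \eqref{grow},
we have $f(x)=f(y)$ for almost all $x,y\in U\setminus B_0(\delta)$ with
$|x-y|\le\kappa\delta$. By Lemma~\ref{tail},
$$
   \iint_{x,y\in U,\ |x-y|\le\kappa\delta}|f(x)-f(y)|\,d\nu(x)\,d\nu(y)
   \le C\delta^3 .
$$
Hence the mollifications of $f$ at scale $\kappa\delta$ have gradients
bounded in $L^1_{\rm loc}(U)$. In other words, the set $\{f=1\}$ has
locally finite perimeter in $U$.

We recall De Giorgi's theorem \cite[Theorem~3.59]{AFP}. The total
variation of $\nabla f$ is the length measure $\cH^1$ on the reduced
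boundary of $\{f=1\}$. At each point $p$ of this boundary the measure
has linear density one, and the rescalings $f(p+\delta\,\cdot)$
converge in $L^1_{\rm loc}$ to the indicator of a half-plane.

Suppose that $f$ is not constant. By Egorov's theorem the reduced
boundary contains a compact set $K$ with $\cH^1(K)>0$ that meets every
disc of small radius $\delta$ in length at most $C\delta$. Let $p\in K$
be outside the countable set of Lemma~\ref{sing}. We claim that there
is $c(p)>0$ such that, for every $n$,
\begin{equation}\label{dens}
   \liminf_{\delta\to0}\ \delta^{-2}\,
   \nu\{x\in B_n(\delta)\colon|x-p|<\delta\}\ \ge\ c(p).
\end{equation}

Assume that the past of $p$ is regular; the other case is symmetric.
Fix $n$, rescale the disc $|x-p|<\delta$ to the unit disc, and call its
points outside $B_n(\delta)$ good. As $\delta\to0$, the set $\{f=1\}$
tends to a half-plane bounded by a line $l$. If the future of $p$ is
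singular, the curve $\gamma$ tends to a line $l'$ outside the unstable
cone. For small $\delta$, almost every good point has an unstable curve
extending by $1$ on both sides. It also has a stable curve, each half
of which has length at least $1$ or ends on $\gamma$. This follows from
\eqref{grow} and Lemma~\ref{sing}.

\textbf{Case 1}: the future of $p$ is regular, or $l'\ne l$. Inside the
unit disc take a disc of radius $\rho\le\kappa/2$, centered on $l$, at
distance more than $2\rho/\kappa$ from $l'$ if $l'$ is present. By (H)
and \eqref{cross}, $f$ is almost everywhere constant on the good points
of this disc. But $f$ takes each of its two values on asymptotically
half of the disc. So asymptotically at least half of the disc is not
good.

\textbf{Case 2}: $l'=l$. There is $\rho\in(0,1/4)$ with the following
property. An unstable curve extending by $1$ on both sides of a point
$x$ with $|x|<\rho$ contains, within length $1/2$ from $x$, two points
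$x_\pm$ on opposite sides of $l$ and at distance at least $\rho$ from
$l$. If almost no point with $|x|<\rho$ is good, we are done. Otherwise
choose a typical good point $x$ there. Almost every good point $y$
within $\kappa\rho/2$ of $x_+$ or $x_-$ has a stable curve extending by
$\rho/2$ on both sides. This curve crosses the unstable curve of $x$,
so $f(y)=f(x)$. On one of these two small discs, however, $f\ne f(x)$
outside a set whose measure tends to zero. So asymptotically none of
that disc is good.

In both cases $\rho$ does not depend on $n$, which proves \eqref{dens}.
Integrate \eqref{dens} over $K$. The theorems of Fatou and Fubini give
$$
   0<\int_K c(p)\,d\cH^1(p)\le
   C\liminf_{\delta\to0}\delta^{-1}\nu(B_n(\delta))\le C\beta_n
$$
for every $n$. This contradicts Lemma~\ref{tail}. \qed\medskip

Our last lemma is proved in \cite{OA} for the double of a triangle. The
argument given there works on any flat surface. We reproduce it because
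we need the general statement.

\begin{lemma}\label{flat}
Let $S$ be a closed oriented flat surface with finitely many cone
points. Let $f$ be a bounded function on its unit tangent bundle that
is invariant under the geodesic flow $\Psi^t$. Then in every flat chart
$f$ depends only on the direction.
\end{lemma}

\noindent\emph{Proof}. We remove the cone points and assume $|f|\le1$.
All norms are in $L^2$. In a flat chart with a complex coordinate, the
derivatives along and across the geodesic are
$$
   X=e^{i\theta}\partial+e^{-i\theta}\db,\qquad
   Y=ie^{i\theta}\partial-ie^{-i\theta}\db .
$$
They commute. Write $u=\sum u_ke^{ik\theta}$. A change of chart
multiplies each $u_k$ by a constant of modulus one, and
$$
   (Xu)_k=\partial u_{k-1}+\db u_{k+1},\qquad
   (Yu)_k=i(\partial u_{k-1}-\db u_{k+1}).
$$
Let $w$, $Xw$ and $Yw$ be in $L^2$ with compact support. Integration by
parts gives $\|\partial w_k\|=\|\db w_k\|$, and therefore
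$$
   \|\partial w_{k-1}\|^2-\|\partial w_{k+1}\|^2
   =\operatorname{Re}\,\la(Xw)_k,-i(Yw)_k\ra .
$$
Sum this in steps of two. If $Xw$ is supported over a set $G\subset S$,
we get
\begin{equation}\label{energy}
   \|\partial w_k\|^2=\|\db w_k\|^2\le\|Xw\|\,\|1_G\,Yw\|
   \qquad\text{for all }k .
\end{equation}

Let $P_\eps$ be convolution in position, at fixed direction, with a
smooth radial probability kernel of radius $\eps$. It is defined at
distance more than $C_0\eps$ from the cone points, for some $C_0$.
There it is symmetric and commutes with $X$ and $Y$. The operators
$\eps YP_\eps$ are uniformly bounded in $L^2$ and in $L^\infty$. By the
density of smooth functions, $\eps\|YP_\eps u\|\to0$ for each fixed
$u\in L^2$.

Suppose that $|h|\le1$ and $Xh=0$. Let $w$ be $P_\eps h$ multiplied by
a cutoff at scale $\eps$ around the cone points. Then $Xw$ is supported
over annuli of area $O(\eps^2)$, on which $Xw$ and $Yw$ are
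$O(1/\eps)$. Applying \eqref{energy} and letting $\eps\to0$ gives
\begin{equation}\label{modes}
   \|\partial h_k\|+\|\db h_k\|\le C\qquad\text{for all }k .
\end{equation}

Fix $m$, and put $F=\sum_{j\ge0}f_{m+2j}e^{i(m+2j)\theta}$. Since
$Xf=0$, we have $XF=e^{i(m-1)\theta}\,\db f_m$, which is in $L^2$ by
\eqref{modes}. Fix $s>0$ and put $\tau=s/\eps$. Let $A$ be the set of
vectors whose geodesics stay at distance more than $(C_0+2)\eps$ from
the cone points during the time $[0,\tau]$. Checking this at time
intervals $\eps$ shows that the complement of $A$ has measure at most
$C(s+\eps^2)$. The function
$$
   g=\frac1\tau\int_0^\tau(f1_A)\circ\Psi^{-t}\,dt
$$
vanishes within distance $(C_0+2)\eps$ of the cone points, and
$$
   |g|\le1,\qquad\|g-f\|^2\le C(s+\eps^2),\qquad\|Xg\|\le C\eps/s .
$$
Put $w=P_\eps g$. As $\eps\to0$ with $s$ fixed,
$$
   |\la XF,Yw\ra|=|\la YP_\eps F,Xg\ra|\le Cs^{-1}\eps\|YP_\eps F\|\to0 .
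$$
By \eqref{energy} with $G=S$, we also have
$\|\partial w_k\|^2=\|\db w_k\|^2\le C/s$. Along a subsequence, $g$ and
$w$ have a common weak limit $h^s$, and the derivatives of the
coefficients $w_{m-2}$ and $w_m$ converge weakly. Hence
$$
   |h^s|\le1,\quad Xh^s=0,\quad\|h^s-f\|^2\le Cs,\quad
   \la\db f_m,(Yh^s)_{m-1}\ra=0 .
$$
The bound \eqref{modes} applies to $h^s$ uniformly in $s$. Letting
$s\to0$, we obtain $\la\db f_m,(Yf)_{m-1}\ra=0$. But $Xf=0$ gives
$(Yf)_{m-1}=-2i\,\db f_m$. Thus $\db f_m=0$ for all $m$, and then also
$\partial f_m=-\db f_{m+2}=0$. \qed\medskip

We finish the proof of Theorem~\ref{main} in three steps.

\medskip 1. Let $f$ be the indicator of a set invariant under the
billiard flow. By Lemma~\ref{local} it equals a constant $a_\Gamma$
almost everywhere on $E_\Gamma$, for each curved wall $\Gamma$. Almost
every collision with a focusing wall belongs to a passage. So, by
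invariance, $f=a_\Gamma$ on almost every link that begins or ends on
$\Gamma$.

Cut the curved walls into short arcs. Along each dispersing arc attach
to $Q$ the region between the arc and its chord. Along each focusing
arc attach the region between the arc and the tangents at its ends.
These regions lie on the outer side of the walls, and we attach them
abstractly, ignoring any overlaps in the plane. The result is a compact
connected flat surface $\hat Q$ with polygonal boundary. Extend $f$ by
the value $a_\Gamma$, for all directions, over the regions attached to
$\Gamma$. Almost every billiard trajectory of $\hat Q$ that crosses
$\Gamma$ carries the value $a_\Gamma$ on both sides of $\Gamma$. So the
extended function is invariant under the billiard flow in $\hat Q$.

\medskip 2. The double of $\hat Q$ is a closed connected oriented flat
surface with finitely many cone points, and $f$ lifts to an invariant
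function of its geodesic flow. By Lemma~\ref{flat} the lift is locally
independent of position. Over an attached region it equals $a_\Gamma$
for all directions. By connectedness it equals $a_\Gamma$ almost
everywhere. Therefore the billiard flow in $Q$ is ergodic, and so is
$T$. In particular almost every trajectory meets a curved wall, and the
Lyapunov exponents are nonzero almost everywhere.

\medskip 3. An ergodic billiard map with nonzero exponents is a
K-automorphism if all its powers are ergodic \cite{KS}, and it is then
Bernoulli \cite{CH,OW}. Suppose that a power of $T$ is not ergodic.
Then there are a root of unity $\zeta\ne1$ and a function $g$ of
modulus one, with finitely many values, such that $g\circ T=\zeta g$.
Let $\Gamma$ be a focusing wall. By Lemma~\ref{local} and its time
reversal, $g$ is constant on the links entering the pocket of $\Gamma$,
and constant on the links leaving it. Hence $\zeta^k$ is the same for
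almost all passages, where $k$ is the number of collisions in the
passage.

Take a ray from an endpoint of $\Gamma$ into the pocket, at a small
angle to $\Gamma$, that leaves through the open chord after some number
$k$ of regular collisions. All but countably many such rays do so.
Reverse it and perturb it slightly. On one side the perturbed rays miss
$\Gamma$ near the endpoint. On the other side they reflect there once
more and then leave. Thus passages with $k$ collisions and passages
with $k+1$ collisions both have positive measure. This gives $\zeta=1$,
a contradiction, and the theorem is proved. \qed

\end{document}
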